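\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\E{\mathbb E}\newcommand\C{\mathbb C}\newcommand\R{\mathbb R}
\newcommand\cS{\mathcal S}\newcommand\cX{\mathcal X}\newcommand\cY{\mathcal Y}
\newcommand\cH{\mathcal H}\newcommand\cR{\mathcal R}\newcommand\cL{\mathcal L}
\newcommand\cB{\mathcal B}\newcommand\sG{\mathsf G}\newcommand\fb{\mathfrak b}
\newcommand\eps{\varepsilon}\newcommand\diam{\operatorname{diam}}
\newcommand\dist{\operatorname{dist}}\newcommand\tr{\operatorname{tr}}

\begin{document}
\title[Ising spin correlations on non-planar periodic graphs]{Universality of Ising spin correlations on non-planar doubly-periodic graphs, and its sharp threshold}
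\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mahfouf proved that critical Ising spin correlations on a planar doubly-periodic graph have the same scaling limit as on the square lattice. We extend this theorem to weakly non-planar models and find where it stops being true. On every such graph, the limit survives small even finite-range interactions and small couplings $\lambda|u-v|^{-2-\alpha}$ with $\alpha>7/4$. On graphs with a rotational symmetry of order at least three, we also cross the threshold. At $\alpha=7/4$ the conformally covariant limit is unchanged, but the normalisation acquires a logarithm with an explicit universal coefficient. For $\alpha$ slightly below $7/4$, the two-point function decays with exponent $2-\alpha$. This proves, at weak coupling, the crossover predicted by Sak.
\end{abstract}

\section{Introduction}
\subsection{General context}
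The scaling limit of critical Ising spin correlations was identified on the square lattice in \cite{CHI} and on isoradial graphs in \cite{CIM}. Using the $s$-embeddings of Chelkak \cite{Che}, Mahfouf \cite{Mah} extended it to all critical planar doubly-periodic graphs. Universality predicts that planarity is not needed. For weak finite-range perturbations of the square lattice, this was proved for the energy in \cite{GGM} and, under square symmetry, for the spin in \cite{OA1}.

The range of the couplings cannot be arbitrary. When they decay like $|x|^{-2-\alpha}$, Sak \cite{Sak} predicted the two-point exponent $\max(1/4,2-\alpha)$. A logarithmic correction at $\alpha=7/4$ was predicted in \cite{BPR}, and the crossover was computed by conformal perturbation theory in \cite{BRRZ}. These arguments are not rigorous, and the threshold is still disputed: \cite{LCD} places it at $\alpha=2$.

\subsection{The Ising model on non-planar doubly-periodic graphs}
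Let $G$ be a planar doubly-periodic graph, with spins on the set $G^\circ$ of its faces, which we call \emph{sites}. Let $\cH=\sum_eJ_e\sigma_{v_-(e)}\sigma_{v_+(e)}$, with periodic $J_e>0$, be critical at $\beta=1$ (see \cite{CDC}). We identify sites with their positions in the canonical periodic $s$-embedding $\cS$ \cite[Lemma 2.3]{Che}. The \emph{type} of a site is its class modulo periods. We write $a^\delta$ for a site of fixed type with $\delta a^\delta\to a$.

The continuum correlations $\langle\cdots\rangle$ are those of \cite{CHI}. In the plane they vanish for odd $n$, and otherwise
\begin{equation}\label{cft}
\langle\sigma_{a_1}\cdots\sigma_{a_n}\rangle_\C^2=2^{-n/2}\sum_{\mu\in\{\pm1\}^n,\ \sum\mu_i=0}\ \prod_{i<j}|a_i-a_j|^{\mu_i\mu_j/2}.
\end{equation}

\begin{theo}[Mahfouf \cite{Mah}]\label{Mah}
Let $\Omega$ be a bounded smooth simply connected domain, approximated by $\delta\Omega^\delta$ in the Hausdorff sense, with wired boundary conditions. For distinct interior points and sites of one type,
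\[
\frac{\E_{\Omega^\delta}[\sigma_{a^\delta}\sigma_{b^\delta}]}{\E_{\Omega^\delta}[\sigma_{c^\delta}\sigma_{d^\delta}]}\longrightarrow\frac{\langle\sigma_a\sigma_b\rangle_\Omega}{\langle\sigma_c\sigma_d\rangle_\Omega}.
\]
Moreover, the numerator divided by $\rho(\delta)^2$ converges to $\langle\sigma_a\sigma_b\rangle_\Omega$ times constants depending on the types, for some $\rho(\delta)=\delta^{1/8+o(1)}$.
\end{theo}

We study the Boltzmann weight
\begin{equation}\label{model}
\exp\beta\Big[\cH+\sum_A\Phi_A\prod_{u\in A}\sigma_u+\lambda\sum_{\{u,v\}}\frac{\sigma_u\sigma_v}{|u-v|^{2+\alpha}}\Big].
\end{equation}
Here $\Phi$ is periodic, of any sign, and supported on even sets of diameter at most a fixed $r_\Phi$. In a domain, $\Omega^\delta$ is the set of sites enclosed by a lattice cycle that follows $\partial\Omega/\delta$ within a fixed distance. The other spins are frozen to $+1$, and the last sum runs over pairs in $\Omega^\delta$.

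We say that \eqref{model} has the \emph{Ising scaling limit}, with normalisation $\rho$, linear map $\mathsf A$ and constants $C_u>0$ depending only on the type of $u$, if two statements hold. First, for every full-plane Gibbs measure $\nu$, every $n$ and all distinct points,
\begin{equation}\label{plane}
\rho(\delta)^{-n}\,\nu[\sigma_{a_1^\delta}\cdots\sigma_{a_n^\delta}]\longrightarrow\prod_jC_{a_j^\delta}\cdot\langle\sigma_{\mathsf Aa_1}\cdots\sigma_{\mathsf Aa_n}\rangle_\C .
\end{equation}
Second, the measure $\nu_{\Omega^\delta}$ in every bounded smooth simply connected domain satisfies
\begin{equation}\label{domain}
\rho(\delta)^{-2}\,\nu_{\Omega^\delta}[\sigma_{a^\delta}\sigma_{b^\delta}]\longrightarrow C_{a^\delta}C_{b^\delta}\langle\sigma_{\mathsf Aa}\sigma_{\mathsf Ab}\rangle_{\mathsf A\Omega}.
\end{equation}
A model is \emph{symmetric} if it is invariant under a rotation of order $3$, $4$ or $6$. By uniqueness of $\cS$, this rotation is Euclidean in $\cS$.

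\subsection{Main results}
\begin{theo}\label{A}
Fix any critical planar doubly-periodic $(G,J)$, a range $r_\Phi$, and $\alpha>7/4$. If $|\lambda|$ and $\max|\Phi_A|$ are small enough, then for some $\beta$ near $1$ the model \eqref{model} has the Ising scaling limit, with $\mathsf A$ near the identity and $\rho(\delta)=\delta^{1/8+o(1)}$. If the model is symmetric, one can take $\mathsf A=\mathrm{id}$ and $\rho(\delta)=\delta^{1/8}$.
\end{theo}

The next theorem is our main result. Writing $c=\cosh\mu$, set
\begin{equation}\label{bdef}
\fb=\frac{\pi^2}2\int_0^\infty\Big[(c+1)(c-\tfrac12)-\frac{(c+1)^{1/2}}{2\pi}\int_0^{2\pi}(c^2-\cos^2\phi)^{3/4}d\phi\Big]d\mu .
\end{equation}
We prove that $\fb>0$. Numerically $\fb\approx1.27$, in agreement with the coefficient $\beta_3$ of \cite{BRRZ}.

\begin{theo}\label{B}
Let $(G,J)$ be critical and symmetric, and let $\Phi=0$. There exist $\alpha_0<7/4$ and $\lambda_0>0$ such that the following holds for $0<\lambda\le\lambda_0$, at the critical value $\beta=\beta_c(\lambda,\alpha)$.
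\begin{enumerate}
\item If $\alpha=7/4$, the model has the Ising scaling limit with $\mathsf A=\mathrm{id}$ and
\[
\rho(\delta)=\delta^{1/8}\big(2\fb\beta\lambda\log\delta^{-1}\big)^{-1/2}.
\]
The sum of the $C_u$ over a fundamental domain equals its area.
\item If $\alpha_0<\alpha<7/4$, then $\nu[\sigma_u\sigma_v]\asymp|u-v|^{-(2-\alpha)}$ for every Gibbs measure $\nu$. In particular the model does not have the Ising scaling limit.
\end{enumerate}
\end{theo}

For instance, on $\mathbb Z^2$ at $\alpha=7/4$ we get $\nu[\sigma_0\sigma_x]\sim(2\fb\beta\lambda|x|^{1/4}\log|x|)^{-1}$.

The results are perturbative. We do not prove Theorem \ref{B} without symmetry, nor the existence of a scaling limit for $\alpha<7/4$.

\subsection{Novelties of the paper and strategy}
We renormalise by conditional expectations in the planar model. This scheme was introduced in \cite{OA1}, for finite-range square-symmetric perturbations of $\mathbb Z^2$. Our tree weights follow \cite{BY}, and our moving cutoff is in the spirit of \cite{Pol}. Three ingredients are added.
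\begin{itemize}
\item The spectral estimate of \cite{OA1} rests on reflection positivity. We obtain ours on every periodic graph from a determinant identity (Sections \ref{s2} and \ref{s3}).
\item Long couplings are represented exactly as products of renormalised spins (Section \ref{s4}). The running coupling is then essentially the two-point function.
\item We compute the flow of this coupling to second order (Section \ref{s5}). This makes rigorous, for the lattice model, the corresponding computation in \cite{BRRZ}.
\end{itemize}
Section \ref{s6} treats bounded domains.

\section{Notations and estimates for the planar model}\label{s2}
We work on the unscaled lattice, with a base site $o$. Balls $B_r$ are centred at $o$ or at the point under discussion, and radii exceed a constant depending on $(G,J)$. We write $\|f\|$ for the supremum norm and $\tau_v$ for translation by a period $v$.

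\subsection{Kadanoff--Ceva formalism}
\emph{Corners} are the edges of the bipartite graph on $G^\bullet\cup G^\circ$, where $G^\bullet$ is the set of (black) vertices of $G$. Its faces, the quads $z=(v_0^\bullet v_0^\circ v_1^\bullet v_1^\circ)$, correspond to the edges of $G$. Put $x_z=e^{-2J_z}=\tan(\theta_z/2)$. A \emph{solution} is a spinor on the corners $c_{pq}=(v_p^\bullet v_q^\circ)$ with
\[
X(c_{pq})=X(c_{p,1-q})\cos\theta_z+X(c_{1-p,q})\sin\theta_z .
\]
Fix a sheet of the double cover. It is enough to impose this at $c_{00}$ and $c_{11}$, which gives one equation per corner. The system reads $KX=0$ with $I-K$ orthogonal. So $K$ and $K^T$ have the same local solutions, and $K^{-1}+K^{-T}=I$.

A \emph{state} is a finite planar graph with weights $x_z\in[0,1]$ and an even set $B$ of marked sites such that $\E\sigma_B>0$. Its matrix $K$ is formed after changing the signs of the weights along paths that pair the marks. We use the following facts \cite{Dub,CCK,Che}.

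\smallskip\noindent(K1) Up to local factors that are even in each weight, $\det K$ is the square of the partition function with $\sigma_B$ inserted. For $c\ne d$ we have $2K^{-1}(c,d)=\E[\chi_c\chi_d\sigma_B]/\E\sigma_B$, where $\chi_c=\mu_{v^\bullet(c)}\sigma_{v^\circ(c)}$. These fermions obey Wick's rule.

\smallskip\noindent(K2) A real solution has a primitive $H_X$, with $H_X(v^\bullet(c))-H_X(v^\circ(c))=X(c)^2$. Differences $H_X-H_Y$ obey the maximum and minimum principles \cite[Proposition 2.11]{Che}, also up to a wired arc \cite[Section 3.1]{Mah}. At a marked site, only the minimum principle for $H_X$ can fail.

\smallskip\noindent(K3) Let $X,Y$ be solutions and $\varphi$ a function on corners and quads. Regrouping by quads gives $X^T[K,\varphi]Y=\sum_cX(c)Y(c)(\varphi(z_c)-\varphi(z'_c))$, where $z_c,z_c'$ are the two suitably ordered quads at $c$. When $\varphi$ is an indicator function, this is a contour integral of the closed form $XY$.

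\subsection{A family of reference models}
After doubling the periods, there is a periodic complex solution $\cX$ with $\cS(v^\bullet(c))-\cS(v^\circ(c))=\cX(c)^2$. Its real and imaginary parts span the periodic solutions, and the primitive $\mathcal Q$ of $|\cX|^2$ is periodic \cite{Che}. The Fourier symbol of $K$ is invertible on the unit torus away from the origin \cite{CDC}. By (K3), its linear part on the kernel is given by the periods of $\cS$ and $\overline\cS$ on the diagonal, and by the vanishing periods of $\mathcal Q$ off it. It is therefore the Dirac operator in the coordinate $\cS$. Fourier inversion gives the following.

\smallskip\noindent(P1) There is a solution $\cY$ with $\cY(c+v)=\cY(c)+v\cX(c)$ for all periods $v$.

\smallskip\noindent(P2) The full-plane inverse of $K$ is $\sG(c,d)=\Re[\varsigma\cX(c)\cX(d)/(c-d)]+O(|c-d|^{-2})$, with an absolute constant $\varsigma\neq0$. Each discrete derivative gains a factor $|c-d|^{-1}$.

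\smallskip\noindent(P3) By the Cauchy formula, a real solution with $|X|\le1$ in $B_R$ equals $\Re[a\cX+b\cY]+O(r^2/R^2)$ in $B_r$. Here $a,b$ are linear in $X$, and $|a|+R|b|\le C$. Thus, along subsequences, $X(c)=\Re[\cX(c)f(c/R)]+o(1)$ with $f$ holomorphic, and $H_X/R\to\frac12\Re\int f^2dz$.

\smallskip
Write $(A\wedge B)(c,d)=A(c)B(d)-A(d)B(c)$ and
\[
D_E=\Im(\cX\wedge\overline\cX),\qquad D_T=\cX\wedge\cY,\qquad D_\partial=\overline\cX\wedge\cY .
\]
Suppose two sites are joined to one black vertex by corners $c,c'$, with $c'$ following $c$ within one turn. Their \emph{charge} is $(D_E,D_T)(c,c')\in\R\times\C$. Such a pair is either an edge of $G^\circ$ or a \emph{diagonal} of one of its faces. All edges have $D_E$ of the same strict sign, because $\arg\cX$ turns by half an angle of the quad.

\begin{lemma}\label{cone}
Every vector of $\R\times\C$ is a combination of charges of edges, with real coefficients, and of diagonals, with nonnegative coefficients.
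\end{lemma}
\begin{proof}
Otherwise some nonzero $D=\Im(\cX\wedge\mathcal Z)$, with $\mathcal Z=a\cY+b\overline\cX$ and $b\in\R$, vanishes on edges and is nonnegative on diagonals. Put $\mathsf x=\overline\cX$, viewed in $\R^2$. On each quad $\mathcal Z=A_z\mathsf x$ for a real matrix $A_z$, and there $D(c,c')=\tr A_z\det(\mathsf x_c,\mathsf x_{c'})$. So $\tr A_z=0$.

Let $c_i$ be the corners around a black vertex. The jump of $A_z$ across $c_i$ is traceless and kills $\mathsf x_i$, so it equals $\gamma_i\det(\mathsf x_i,\cdot)\mathsf x_i$. Then
\[
D(c_{i-1},c_{i+1})=\gamma_i\det(\mathsf x_{i-1},\mathsf x_i)\det(\mathsf x_i,\mathsf x_{i+1}),
\]
whence $\gamma_i\ge0$. The jumps add up to zero, so $\sum\gamma_i\det(\mathsf x_i,\cdot)^2=0$ and all $\gamma_i$ vanish. Thus $A_z$ is constant and $\mathcal Z$ is periodic. This forces $a=0$, and then $b=0$.
\end{proof}

Apply the lemma to $(0,\pm1)$ and $(0,\pm i)$, and enlarge the periods so that the diagonals used can be placed far apart. We get a piecewise linear family of pair interactions $\cH(t)$, $t\in\C$, with charge $(0,t)$ per period. For small $t$, the model $\cH+\cH(t)$ is a planar ferromagnet, with a continuous critical point $\beta_t$. We call $\beta_t(\cH+\cH(t))$ the \emph{reference model}, and write $\E$ for its expectation. Its embedding is $\cS_t=\mathsf A_t\cS+O(1)$ with $\mathsf A_t$ linear. Complex coordinates refer to $\cS_t$, while balls do not depend on $t$. In the symmetric case we only use $t=0$, with the original periods doubled and $\cY$ chosen equivariant.

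All estimates below are uniform in small $t$. For (P1)--(P3) this holds because the symbol is continuous in $t$, a zero coupling being the weight $x=1$. Only the isolated quads of the diagonals can degenerate, so the assumptions \textsc{Lip} and \textsc{Exp-Fat} of \cite{Che,MahRSW} hold uniformly. This gives two further facts.

\smallskip\noindent(P4) For a solution in $B_{2r}$, we have $\max_{B_r}X^2\le Cr^{-1}\operatorname{osc}_{B_{2r}}H_X$ \cite[Section 2.6]{Che}.

\smallskip\noindent(P5) Primal and dual FK circuits exist in annuli of fixed shape with probability bounded below, under any boundary conditions \cite{MahRSW}.

\smallskip
We also use \cite[Lemma 2.2]{OA2}. In a ferromagnet, fix the spins on a set $F$. Changing the conditioning on a set $I'$ changes the probability of any configuration on a set $I$ by a factor at most $\exp(4\operatorname{artanh}q)$. Here $q$ is the FK probability that $I$ and $I'$ are connected, when each is wired and $F$ is deleted. By (P5), boundary conditions on $B_R$ thus change the law in $B_r$, $r\le R/2$, by a density $\exp O((r/R)^c)$, also in the presence of frozen spins. We call this \emph{mixing}.

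\subsection{An a priori bound}
\begin{lemma}\label{apriori}
Let $\mathcal U$ be open and connected. Consider all states that agree with the reference in $r\mathcal U$ and have no mark there. As $r\to\infty$, the kernels $rK^{-1}$ are locally uniformly bounded off the diagonal of $\mathcal U^2$, and $r(K^{-1}-\sG)$ is locally uniformly bounded near it.
\end{lemma}
\begin{proof}
\textbf{Step 1: a Harnack inequality.} Let $u=\mathrm{const}-H_X\ge0$ in $B_{2R}$. We claim that for $p\ge5$,
\begin{equation}\label{harnack}
\max_{B_R}u\le C_p\big(u(0)+R^{-p}\max_{B_{2R}}u\big).
\end{equation}
By (P3), (P4) and the classical Harnack inequality, for each $\eta>0$ and all large $\varrho$ we have $\max_{B(y,\varrho)}u\le4u(y)+\eta\max_{B(y,2\varrho)}u$.

Let $x$ maximise $u(x)(1-|x|/2R)^p$, with value $m$. If $|x|\le2R/3$, take $y=0$ and $\varrho=2R/3$ to get $m\le4u(0)+3^p\eta m$. Otherwise take $\varrho=R-|x|/2$, and $y$ at distance $\varrho$ from $x$ towards $0$. This gives $m\le(4(2/3)^p+2^p\eta)m<m$, unless $\varrho$ is bounded. Either case proves \eqref{harnack}.

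\textbf{Step 2: a polynomial bound.} The high-temperature expansion and Griffiths' inequality give
\[
|\E[\chi_c\chi_d\sigma_B]|\le\E[\sigma_{v^\circ(c)}\sigma_{v^\circ(d)}\sigma_B]\le\E\sigma_B/\E[\sigma_{v^\circ(c)}\sigma_{v^\circ(d)}].
\]
By (P5), $|K^{-1}|\le r^C$ locally. So the last term of \eqref{harnack} is negligible below.

\textbf{Step 3: conclusion.} Let $X=K^{-1}(\cdot,d)$, let $\mathsf D\Subset r\mathcal U$ be a macroscopic disc centred at $d$, and let $m=r\max_{\mathsf D}|X-\sG(\cdot,d)|$. By (K2), the maximum of $H_X$ outside $\frac12\mathsf D$ is attained on its boundary. Then \eqref{harnack} and (P4) give $r|X|\le C(m+1)$ locally outside $\frac12\mathsf D$.

If $m\to\infty$, then $rX/m$ has a nonzero holomorphic limit $f$ on a neighbourhood of the closed disc. The harmonic function $\Re\int f^2$ has the same maximum on $\mathsf D$ as on $\frac12\mathsf D$. So $f=0$, a contradiction.
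\end{proof}

\subsection{A determinant identity}
Modify a state inside a circle (index $1$), outside it (index $2$), or both, away from the circle. Moving or adding marks counts as a modification. Let $\mathsf Z_0,\mathsf Z_1,\mathsf Z_2,\mathsf Z_{12}$ be the partition functions with the marks inserted, and let $D_i=K_i^{-1}-K^{-1}$, an antisymmetric matrix. Let $\Pi$ be the projection on the inside and $M=[K,\Pi]$. For a circle of radius $r$, the matrix $M$ has $O(r)$ bounded entries. We claim that
\begin{equation}\label{det}
\Big(\frac{\mathsf Z_{12}\mathsf Z_0}{\mathsf Z_1\mathsf Z_2}\Big)^2=\det(I+D_1MD_2M^T).
\end{equation}
Indeed, write $K_1=K+\Delta$ and $T=(I+\Delta K^{-1})^{-1}\Delta$, so that $D_1=-K^{-1}TK^{-1}$. By (K1), the left side is $\det(I+T\Pi D_2\Pi)$. As $\Pi KD_2=0$, we have $\Pi D_2\Pi=K^{-1}NK^{-T}$ with $N=MD_2M^T$. Finally $K^{-T}=I-K^{-1}$ and $NT=0$, which gives \eqref{det}. The identity passes to infinite volume.

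Define $\pi(r)^2=\E[\sigma_o\sigma_{o'}]$, where $o'$ is a site of the type of $o$ nearest to $o+r$. We need the following full-plane form of Theorem \ref{Mah}, uniformly in $t$.

\begin{prop}\label{conv}
For sites of the type of $o$ with $u_j/r\to a_j$ distinct, we have $\pi(r)^{-n}\E\prod\sigma_{u_j}\to\langle\prod\sigma_{a_j}\rangle_\C$, uniformly in $t$.
\end{prop}
\begin{proof}
Take marks at macroscopically distinct points. By Lemma \ref{apriori}, a column of $rK^{-1}$ has subsequential limits $f$. These are holomorphic spinors with the pole prescribed by (P2). The function $h=\Re\int f^2$ is single-valued, and bounded above away from the pole by (K2). So near a mark $a$ it is a nonnegative multiple of $\log|z-a|$ plus a harmonic function, that is,
\begin{equation}\label{branch}
f(z)=(z-a)^{-1/2}(f_0+f_1(z-a)+\cdots),\qquad f_0\in\R .
\end{equation}
Likewise $f=O(1/z)$ at infinity. These conditions determine $f$. Indeed, for a difference of two such functions, the residues of $f^2$ are nonnegative and sum to zero. So $f^2$ is entire and vanishes at infinity.

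By (K3), each trace of a power of $D_1MD_2M^T$ now converges to a contour integral that does not depend on the lattice. The Fredholm series is dominated. Hence
\[
\frac{\E[\sigma_{u'}\sigma_B]\,\E[\sigma_u\sigma_v]}{\E[\sigma_u\sigma_B]\,\E[\sigma_{u'}\sigma_v]}
\]
has the same limit as on $\mathbb Z^2$, whenever $u,u'$ lie in a small macroscopic disc away from $v$ and $B$. This limit is given by \eqref{cft}, by \cite{CHI}.

Put $F(x)=\log\E[\sigma_o\sigma_{o+x}]+\frac14\log|x|$ on periods. Taking $|B|=1$ shows that $F(x+y)-F(x)$ is asymptotically independent of $x$, for small macroscopic $y$. Since $F$ is even, this increment changes sign under $x\mapsto-x-y$. So it tends to zero, which settles $n=2$.

Moving one point at a time, ratios of $n$-point functions converge. The constant is fixed by bringing the points close in pairs, where correlations factorise by (P5).
\end{proof}

By (P5), the plus magnetisation at the centre of $B_r$ is $\asymp\pi(r)$, and the wired crossing probability of $B_R\setminus B_r$ is $\asymp\pi(R)/\pi(r)$. By the proposition, for every $\eta>0$,
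\begin{equation}\label{potter}
C_\eta^{-1}(r/R)^{1/8+\eta}\le\pi(R)/\pi(r)\le C_\eta(r/R)^{1/8-\eta}.
\end{equation}

\section{Conditional expectations of local functions}\label{s3}
Let $\E^\xi_R$ be the reference expectation in $B_R$ with boundary condition $\xi$, and put $\|f\|_R=\max_\xi|\E^\xi_Rf|$. We first reduce arbitrary $f$ and $\xi$ to planar ferromagnets.

An \emph{inner filling} $\eta$ is a choice of weights in $\{0,1\}$ inside a cycle of radius about $Cr$, possibly with one mark on this cycle. Let $u_\eta$ be the factor by which it multiplies the Boltzmann weight, normalised to have mean one, and then multiplied by the marked spin if there is one. An \emph{outer filling} $\omega$ is defined in the same way outside $B_{R/C}$, on a finite graph. We write $\E_\omega$ for its expectation, with the marked spin inserted.

\begin{lemma}\label{fill}
An even (odd) function $f$ on $B_r$ has the same conditional expectation in $B_{2Cr}$ as a combination $\sum c_\eta u_\eta$ of unmarked (marked) fillings, with $\sum|c_\eta|\le C\|f\|$. On even (odd) functions on $B_{R/C}$, each $\E^\xi_R$ equals a combination $\sum c_\omega\E_\omega$ of unmarked (marked) fillings, with $\sum|c_\omega|\le C$.
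\end{lemma}
\begin{proof}
By conditioning, assume that $f$ depends on the spins of a cycle $\gamma$ of radius about $2r$. Reveal the FK configuration inside the cycle $\gamma'$ of radius $Cr$. Given it, the spins follow the Ising model of an inner filling. Let $N$ be the number of its clusters that meet both cycles.

Average $f$ over the spins of the other clusters meeting $\gamma$, and close the edges of those clusters. This does not affect the outside. We obtain a function of $N$ spins. Choose $N-1$ arcs of $\gamma$, with isolated interior sites, that join the $N$ clusters into a tree. Each monomial is a product of factors $\sigma_i\sigma_j=2\cdot\mathbf 1_{\sigma_i=\sigma_j}-1$ over some of these arcs, times one marked spin if it is odd. Conditioning on such equalities amounts to opening the arcs. So the total mass of the coefficients is at most $\|f\|$ times the expectation of $6^N$.

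The $N$ clusters are separated by dual crossing clusters. Exploring those one at a time, (P5) shows that each further one has conditional probability at most $1/12$, if $C$ is large. This proves the first claim.

For the second, mixing gives $\E_R^\xi f=\E[fg]$ with $g$ bounded and supported near $\partial B_{R/2}$. Apply the same argument to $g$, exchanging inside and outside.
\end{proof}

For even local $f$, put $D_f(c,d)=\frac12\operatorname{Cov}(f,\chi_c\chi_d)$, with the disorder line avoiding the support of $f$. Define the \emph{charges}
\[
Q_*(f)=\tfrac12\tr(D_fMD_*M^T),\qquad *\in\{E,T,\partial\},
\]
using any large circle; by (K3) the choice is irrelevant. They are linear, continuous in $t$, zero on constants, and unchanged by conditional expectations in finite sets. By (P1), $Q_E$ and $Q_T$ are translation invariant, while $Q_\partial(\tau_vf)-Q_\partial(f)$ is a fixed nonzero multiple of $vQ_E(f)$. By Wick's rule, $(Q_E,Q_T)(\sigma_u\sigma_v)$ is twice the charge in Lemma \ref{cone}, up to a global sign.

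\begin{prop}\label{ope}
Let $f$ depend on the spins in $B_r$, and let $R\ge r$.
\begin{enumerate}
\item If $f$ is even, then $|Q_E(f)|\le Cr\|f\|$, $|Q_T(f)|+|Q_\partial(f)|\le Cr^2\|f\|$, and
\[
\E_R^\xi f=\E f+b_EQ_E(f)+\Re[b_TQ_T(f)+b_\partial Q_\partial(f)]+O((r/R)^3\|f\|).
\]
The coefficients depend only on $R$ and $\xi$, and $R|b_E|+R^2|b_T|+R^2|b_\partial|\le C$.
\item If $f$ is odd, the limit $Q_\sigma(f)=\lim_{y\to\infty}\E[f\sigma_y]/\E[\sigma_o\sigma_y]$ exists and is translation invariant. Moreover,
\[
|Q_\sigma(f)|\le C\|f\|/\pi(r),\qquad\|f-Q_\sigma(f)\sigma_o\|_R\le C(r/R)\|f\|.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Put $\eps=r/R$, which we may assume small.

\textbf{Even functions.} By Lemma \ref{fill} it suffices to expand $\E_\omega u_\eta$. This is the square root of \eqref{det}, taken on a circle of radius $\asymp r$. By Lemma \ref{apriori}, $D_1=D_{u_\eta}$ is $O(1/r)$ on this circle, which bounds the charges. Also $D_2=O(1/R)$ in $B_{R/C}$.

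Apply (P3) to $D_2$ in each variable. By antisymmetry, on the circle
\[
D_2=b_ED_E+\Re[b_TD_T+b_\partial D_\partial]+O(r^2/R^3).
\]
The matrix $N=D_1MD_2M^T$ has $O(r)$ rows and entries $O(\eps/r)$. Hence
\[
\det(I+N)^{1/2}=1+\tfrac12\tr N+\tfrac18(\tr N)^2-\tfrac14\tr N^2+O(\eps^3).
\]
For the leading term $b_ED_E$ the quadratic part vanishes, because $D_1$ and $MD_EM^T$ are antisymmetric and the latter has rank at most two. So the quadratic part is $O(\eps^3)$, which proves (1).

\textbf{Odd functions.} Fix $\eps$ and let $r\to\infty$. For marked fillings, $0<\E_\omega u_\eta\le C\eps^{1/8}$ by mixing and Proposition \ref{conv}.

Apply \eqref{det} to the state with outer filling $\omega$ and inner mark $o$. The modifications replace this mark by $\eta$, and $\omega$ by $\omega'$. Again $D_1=O(1/r)$ on the circle. The limits of $RD_2$ have the form \eqref{branch} in each variable, with bounded coefficients. The coefficient of $z^{-1/2}w^{-1/2}$ is an antisymmetric tensor on a real line, so it vanishes. Hence $D_2=O(\eps/r)$ on the circle, and all cross-ratios of the array $\E_\omega u_\eta$ are $1+O(\eps)$.

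By Lemma \ref{fill}, for odd $f,f'$ on $B_r$,
\[
|\E^\xi_Rf\,\E^+_Rf'-\E^\xi_Rf'\,\E_R^+f|\le C\eps^{5/4}\|f\|\|f'\|.
\]
Take for $f'$ the conditional expectation of $\sigma_o/\pi(r)$ in $B_r$. We get $\|f-a\sigma_o\|_R\le C\eps^{9/8}\|f\|$ with $|a|\le C\|f\|/\pi(r)$. Now fix $\eps$ with $C\eps^{9/8}\le\eps$, and iterate on the remainder. By \eqref{potter} the successive coefficients are summable, and their sum is $Q_\sigma(f)$. Translation invariance follows from Proposition \ref{conv}.
\end{proof}

By Griffiths' inequality $Q_\sigma(\sigma_u)>0$. By (2), Proposition \ref{conv} holds for all types, with $\sigma_u/Q_\sigma(\sigma_u)$ in place of $\sigma_u$.

\section{The renormalisation flow}\label{s4}
\subsection{One step}
Let $\ell_k=\ell_0L^k$, where $\ell_0$ is a large geometric constant and the integer $L$ is chosen later. In this subsection $C$ does not depend on $L$. Tile the plane by closed parallelograms, with vertices on $\ell_k$ times the lattice of periods. In the symmetric case use squares or equilateral triangles, with the origin at a centre of rotation.

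A \emph{polymer} $P$ is a finite nonempty set of $k$-tiles, not necessarily connected. Let $P^+$ be the set of $(k+1)$-tiles touching a $(k+1)$-tile that contains a tile of $P$. Let $\E_P$ resample, in the reference model, the sites at distance more than the longest edge from the complement of $P$.

An \emph{interaction} $V$ assigns to each $P$ a function $V_P$ of the spins in $P$. Two interactions are \emph{equivalent} if they define the same Gibbs specification. Put $\kappa_k=C_0\ell_k$ with $C_0$ large. For $\kappa\in[\kappa_k,\infty]$, set
\[
w(P)=3^{|P|}\min_{\mathcal T}\prod_{e\in\mathcal T}|e|,\qquad
\|V\|_{k,\kappa}=\sup_b\sum_{P\ni b}w(P)\Big(1+\frac{\diam P}\kappa\Big)^3\|V_P\|.
\]
Here $b$ is a tile, $\mathcal T$ runs over the trees on $P$, and $|e|$ is the distance in the touching graph of tiles. The weights are submultiplicative on touching polymers. For a family $(V^i)$, the norm $\|V^\bullet\|^\Sigma$ is obtained by replacing $\|V_P\|$ with $\sum_i\|V^i_P\|$.

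For an optimal tree put $\bar e=\min(|e|,L)$ and $\gamma(P)=\prod(1+\bar e)^{1/2}$. Then, for large $L$,
\begin{equation}\label{gain}
e^{3|P^+|}w(P^+)\le Cw(P)/\gamma(P).
\end{equation}
To see this, delete the edges longer than $L$. A remaining subtree of length $s$ contributes a connected set of at most $C(1+s/L)$ tiles to $P^+$. So the left side is at most $C\prod C^{\bar e/L}|e|/\bar e$. It remains to note that $C^{\bar e/L}\le2\bar e^{1/2}$ for $1\le\bar e\le L$.

Summing over sets $\mathcal F$ of polymers, define
\[
\Xi(V)=\sum_{\mathcal F}\E_{(\bigcup\mathcal F)^+}\prod_{P\in\mathcal F}(e^{V_P}-1),\qquad\text{so that}\quad\E\,\Xi(V)=\E e^V .
\]
Each term factorises over the components of $\{P^+\}$ under touching. So for each spin configuration, $\Xi(V)$ is the partition function of a hard-core gas. Let $\cR V=\log\Xi(V)$, with each cluster of its cluster expansion assigned to the union of its polymers.

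\begin{lemma}\label{map}
For $\kappa\ge\kappa_{k+1}$, the map $\cR$ is analytic and bounded from a ball for $\|\cdot\|_{k,\kappa}$ to $\|\cdot\|_{k+1,\kappa}$, with radius and bound depending only on $L$. The bounds on its derivatives also hold for $\Sigma$-norms. Moreover:
\begin{enumerate}
\item The term $(\cR V)_{P'}$ depends only on the $V_P$ with $P^+\subset P'$. The derivative $\cL=D\cR(0)$ places $\E_{P^+}V_P$ on $P^+$.
\item Let $F,F'$ be summable interactions, and let $FF'$ place $F_PF'_{P'}$ on $P\cup P'$. Then, as functions,
\[
D\cR(V)[FF']=D\cR(V)F\cdot D\cR(V)F'+D^2\cR(V)[F,F'].
\]
\item If $\nu$ is Gibbs for the reference plus $V$, there is a Gibbs measure $\nu'$ for the reference plus $\cR V$ such that $\nu[e^F]=\nu'[e^{\cR(V+F)-\cR V}]$, for all small $F$ supported on polymers meeting a fixed bounded set.
\end{enumerate}
\end{lemma}
\begin{proof}
Regrouping by $P^+$ costs a factor $CL^2$ and, by \eqref{gain}, leaves a spare factor $e^{3|P^+|}$. The Mayer sum over connected families and the cluster expansion \cite{KP} each use a factor $e^{|P^+|}$. Both are bounded term by term by tree sums. This gives the bounds and (1).

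The derivative $D\Xi(V)F$ is obtained by inserting $F_P$ in every term of $\Xi$ and adding $P$ to $\bigcup\mathcal F$. Hence $D\Xi[FF']=D^2\Xi[F,F']$, which is (2).

For (3), condition $\nu$ outside a large set and apply the same expansion with the exterior frozen. The resulting interaction has bounded norm, and by (1) it agrees with $\cR V$ on the polymers inside the set. Let $\nu'$ be a limit point as the set grows.
\end{proof}

For an even periodic interaction $U$, write $\|U\|_k=\|U\|_{k,\kappa_k}$ and
\[
q_k(U)=\sum_{P\bmod\text{translations}}\big(Q_E(U_P)/\ell_k,\ Q_T(U_P)/\ell_k^2\big).
\]
Then $|q_k(U)|\le C\|U\|_k$. For symmetric $U$ the second component vanishes. Let $\mathsf D$ multiply the first component by $L$ and fix the second.

For a site $u$, let $P_0^u$ consist of the $0$-tiles touching a tile that contains $u$. Put $\sigma_u/Q_\sigma(\sigma_u)$ on it, call this $S_0^u$, and set $S^u_{k+1}=\cL S^u_k$. Then $S_k^u$ lives on one polymer $P_k^u$ with boundedly many tiles. It has $Q_\sigma(S^u_k)=1$ and $\|S_k^u\|\le C\pi_k$, where $\pi_k=\pi(\ell_k)$. An interaction is \emph{rooted} at $u$ if all its polymers contain $P_k^u$.

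\begin{lemma}\label{lin}
There are linear maps $\Gamma$ and $\sharp$, of norm at most $C_L$, respecting the symmetries, with the following properties.
\begin{enumerate}
\item $\Gamma U$ is equivalent to $U$, we have $q_{k+1}(\cL\Gamma U)=\mathsf Dq_k(U)$, and
\[
\|\cL\Gamma U\|_{k+1}\le CL^{-1}\|U\|_k+CL|q_k(U)|.
\]
\item If $W$ is odd and rooted at $u$, then $W^\sharp$ is the same function as $W$, and $(S_k^u)^\sharp=S_k^u$. If $Q_\sigma(W)=0$, then $\|\cL W^\sharp\|_{k+1,\kappa}\le CL^{-1/2}\|W\|_{k,\kappa}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $P$ \emph{local} if $\diam P\le c\ell_{k+1}$ for a small constant $c$, and write $d=\diam P/\ell_k$. Both maps leave non-local terms unchanged.

(1) Share each local $U_P-\E U_P$ equally among the tiling vertices of $P$. Let $f_x$ be the total received by the vertex $x$. Place it on the polymer of tiles within distance $\ell_{k+1}$ of $x$.

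Let $\hat e$ be $\ell_k$ times the conditional expectation in $B_{\ell_k}$ of a centred edge energy. It is bounded, and $|Q_E(\hat e)|\asymp\ell_k$. Subtract from $f_0$ a combination of the two lattice gradients $\tau_v\hat e-\hat e$, so that $Q_\partial(f_0)=0$. The coefficients are $O(\|U\|_k)$. Do the same, by translation, at every vertex; the gradients then sum to zero. In the symmetric case $Q_\partial(f_0)$ already vanishes. This defines $\Gamma U$.

There are $CL^2$ tiles in a larger tile. Non-local terms gain a factor $L^{-3}$ in the weight. So they contribute $CL^{-1}\|U\|_k$, directly and through their charges. For local terms, the error $(d/L)^3$ of Proposition \ref{ope}(1) is paid for by the weight $d^3$. What remains is the total charge of $f_0$. This proves (1).

(2) For each local $P$, move $Q_\sigma(W_P)S_k^u$ from $P$ to $P^u_k$. By Proposition \ref{ope}(2), what is left on $P$ gains a factor $Cd/L$, and $w(P)\ge cd$. Non-local terms gain $CL^{-1/2}$ by \eqref{gain}. If $Q_\sigma(W)=0$, the total moved is the opposite of the non-local charge. By \eqref{potter}, this is at most $CL^{-5/6}\|W\|/\pi_k$.
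\end{proof}

\subsection{Long couplings}
Let $\vartheta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The model with \emph{cutoff} $\kappa$ has the long couplings
\[
\mathsf J^\kappa_{uv}=\beta\lambda|u-v|^{-2-\alpha}\vartheta(|u-v|/\kappa).
\]
We renormalise all these models at once. Let $U_0$ be the exponent of \eqref{model} with cutoff $\kappa_0$, minus the reference Hamiltonian. Let $W_0^{u,\kappa}=\sigma_u$ on $P_0^u$, and $W_0^{I,\kappa}=0$ for sets $I$ of two or more sites. Define recursively
\begin{equation}\label{V}
V_k^\kappa=\Gamma U_k+\int_{\kappa_k}^\kappa\sum_{\{u,v\}}\partial_{\kappa'}\mathsf J_{uv}^{\kappa'}\,\big(W_k^{u,\kappa'}W_k^{v,\kappa'}+W_k^{uv,\kappa'}\big)\,d\kappa',
\end{equation}
and $U_{k+1}=\cR(V_k^{\kappa_{k+1}})$. Let $W^{I,\kappa}_{k+1}$ be the coefficient of $\zeta_I=\prod_{u\in I}\zeta_u$ in $\cR(V_k^\kappa+\sum_{I'}\zeta_{I'}W_k^{I',\kappa})$, followed by $\sharp$ when $|I|=1$.

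The interaction $V^\kappa_{k+1}$ is equivalent to $\cR V_k^\kappa$. Indeed, this holds at $\kappa=\kappa_{k+1}$, and by Lemma \ref{map}(2) the $\kappa$-derivatives agree. We omit $\kappa$ when it is infinite. By Lemma \ref{map}(3), each Gibbs measure $\nu$ of \eqref{model} yields Gibbs measures $\nu_k$ for $V_k$, with
\begin{equation}\label{corr}
\nu\Big[\prod_{u\in I}\sigma_u\Big]=\nu_k\Big[\sum_{\text{partitions of }I}\ \prod_{\text{parts }I'}W_k^{I'}\Big].
\end{equation}

Put $Z_k^{u,\kappa}=Q_\sigma(W_k^{u,\kappa})$. Fix representatives of the types inside one $0$-tile. Let $\bar Z_k$ be the sum of their $Z_k^u$, divided by the area of a fundamental domain. Define the \emph{running coupling}
\[
\lambda_k=\beta|\lambda|\,m_k^2\,\ell_k^{-2-\alpha},\qquad m_k=\ell_k^2\pi_k\bar Z_k .
\]
We measure the flow against a sequence $s_k$. Fix $L$ large, and then a small constant $c_0$.
\begin{itemize}
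\item \emph{Case A}, $\alpha>7/4$. Take $s_k=s_0\theta^k$ with $\max(\frac12,L^{7/4-\alpha})<\theta<1$, and take $|\lambda|,|\Phi|\ll s_0$.
\item \emph{Case B}, the setting of Theorem \ref{B}, with $\alpha$ close to $7/4$. Take $s_k=\lambda_k/c_0$. By Proposition \ref{power} below, whose proof uses only Case A, we may replace $\pi_k$ by $\ell_k^{-1/8}$. We also rescale $Q_\sigma$ so that $\E[S^u_0S_0^v]\sim|u-v|^{-1/4}$.
\end{itemize}
The parameters range over $|\beta-\beta_t|+|t|\le Cs_0$. The flow is \emph{admissible} up to $k$ if $|q_j(U_j)|\le s_j\le s_*$ for $j\le k$, where $s_*$ is a small constant chosen last. Constants may now depend on $L$.

\begin{prop}\label{flow}
Along an admissible flow, $\lambda_k\le c_0s_k$, $s_{k+1}/s_k\in[\frac12,2]$, and:
\begin{enumerate}
\item $\|U_k\|_k\le C_*s_k$, and $\kappa\|\partial_\kappa V_k^\kappa\|_{k,\kappa}\le C\lambda_k(\ell_k/\kappa)^{1/2}$.
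\item $W_k^{u,\kappa}=Z_k^{u,\kappa}(S_k^u+O(s_k\pi_k))$, also in $\Sigma$-norm over $u$, with error $O(s_km_k)$. Both $Z^{u,\kappa}_{k+1}/Z_k^{u,\kappa}$ and $Z_k^{u,\kappa}/Z_k^u$ are $1+O(s_k)$.
\item $Z_k^u/Z_k^{u'}=1+O(s_k^c)$ for sites of the same type. For two representatives, this ratio is bounded above and below, and converges if the flow is admissible forever.
\item Suppose the points of $I$ are at least $\kappa_k$ apart, and $|I|\ge2$. Then $\|W^I_k\|\le C_{|I|}s_k(\pi_k\bar Z_k)^{|I|}$, if $|I|=2$ or if $s_k\to0$.
\end{enumerate}
\end{prop}
\begin{proof}
We argue by induction on $k$. By (1), $\|V_k^\kappa\|_{k,\kappa}=O(s_k)$.

\textbf{Step 1: one source.} Let $R_k$ be $W_k^{u,\kappa}-Z_k^{u,\kappa}S_k^u$ before $\sharp$ is applied, and drop the superscripts. Then $Q_\sigma(R_k)=0$ and
\[
R_{k+1}=\cL R_k^\sharp+(D\cR(V_k)-\cL)W_k-(Z_{k+1}-Z_k)S_{k+1}.
\]
Since $\cL$ preserves $Q_\sigma$, we have $Z_{k+1}=Z_k(1+O(s_k))$. By Lemma \ref{lin}(2) and \eqref{potter}, the quantity $\hat R_k=R_k/(\pi_kZ_k)$ satisfies
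\[
\|\hat R_{k+1}\|\le\tfrac14\|\hat R_k\|+O(s_k).
\]
The same computation holds in $\Sigma$-norm. There the linear term gains a factor $CL^2$, and $m_k$ grows by the matching factor.

The pair $(\hat R_{k+1},\log(Z_{k+1}/Z_k))$ is a Lipschitz function of $\hat R_k$, $V_k$ and $S_k/\pi_k$. Its first component is a contraction in $\hat R_k$. So changing $V_j$ or $S_j/\pi_j$ by $d_j$, for $j<k$, changes $\log Z_k$ by at most $C\sum d_j$. Changing $\kappa$ to $\infty$ gives $d_j\le Cs_j(\ell_j/\kappa)^{1/2}$, which completes (2). Changing the representative gives $d_j\le C/(\ell_j\pi_j)$, which proves the second part of (3).

\textbf{Step 2: several sources.} Suppose the points of $I$ are $\kappa_{k+1}$ apart. The polymers of $W_k^I$ contain all of them. From each point a path of the tree runs to distance $L$, and each edge lies on at most two such paths. So $\gamma(P)\ge L^{|I|/4}$. This gain beats the decay $(\pi_{k+1}/\pi_k)^{|I|}\ge(cL^{-1/6})^{|I|}$. The correction $D\cR(V_k)-\cL=O(s_k)$ is harmless in the two stated cases.

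The other terms of $W^I_{k+1}$ are multilinear in the $W_k^{I'}$ with $I'\subsetneq I$. They vanish when $V_k=0$ and the only sources are the $S_k^u$, whose enlarged polymers do not touch. So they are $O(s_k(\pi_k\bar Z_k)^{|I|})$, which gives (4). In the same way, the family of pairs at distance at least $\kappa_k$ satisfies $\|W_k^{\bullet\bullet,\kappa}\|^\Sigma=O(s_km_k^2)$.

\textbf{Step 3: the interaction.} In \eqref{V}, the factor $\kappa\partial_\kappa\mathsf J^\kappa$ is $O(|\lambda|\kappa^{-2-\alpha})$ and is supported on $|u-v|\asymp\kappa$. The link from $u$ to $v$ costs $C\kappa/\ell_k$ in the weight, and there are $C(\kappa/\ell_k)^2$ choices for the tile of $v$. Hence
\begin{equation}\label{tail}
\kappa\|\partial_\kappa V_k^\kappa\|_{k,\kappa}\le C|\lambda|\kappa^{-2-\alpha}\big((\kappa/\ell_k)^3(\|W^\bullet_k\|^\Sigma)^2+\|W_k^{\bullet\bullet}\|^\Sigma\big)\le C\lambda_k(\ell_k/\kappa)^{\alpha-1}.
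\end{equation}
Here we only need $Z_k^u\le C\bar Z_k$, which follows from (2) and (3) at the previous scale. Therefore
\begin{equation}\label{Urec}
U_{k+1}=\cL\Gamma U_k+O(\lambda_k)+O(s_k^2),
\end{equation}
and the constant in $O(\lambda_k)$ depends on neither $c_0$ nor $C_*$. Lemma \ref{lin}(1) now gives $\|U_{k+1}\|\le C_*s_{k+1}$, for $C_*$ large and $s_*$ small. In Case A the $Z_k^u$ stay bounded, so $\lambda_k\le c_0s_k$ by \eqref{potter}. In Case B, $\lambda_{k+1}/\lambda_k=L^{7/4-\alpha}(1+O(s_k))$.

\textbf{Step 4: translation invariance.} Let $F$ depend on boundedly many $k$-tiles. Condition $\nu_k$ outside a ball of radius $N\ell_k$ and use mixing. This gives
\[
\nu_k[F]=\E F+O(N^2s_k+N^{-c})\|F\|=\E F+O(s_k^c)\|F\|
\]
for a suitable $N$. So for points at mutual distances $\asymp\kappa_k$, and at least $\kappa_k$, the identity \eqref{corr} gives
\begin{equation}\label{main}
\nu\Big[\prod_{u\in I}\sigma_u\Big]=\prod_{u\in I}Z_k^u\cdot\Big(\E\prod_{u\in I}S_0^u+O(s_k^c\pi_k^{|I|})\Big),
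\end{equation}
whenever (4) applies. Take $|I|=2$ and a periodic Gibbs measure $\nu$. For a period $x$, the ratios $y_u=Z_k^{u+x}/Z_k^u$ satisfy $y_uy_v=1+O(s_k^c)$. Using three points at such distances gives $y_u=1+O(s_k^c)$. This completes (3).
\end{proof}

\subsection{Tuning the parameters}
\begin{prop}\label{tune}
Suppose that $s_k\le s_*/2$ along every admissible flow. Then some choice of $(\beta,t)$ gives a flow that is admissible forever.
\end{prop}
\begin{proof}
Put $y_k=q_k(U_k)/s_k$. It is continuous in the parameters, by dominated convergence. By \eqref{Urec}, as long as $|y_k|\le1$,
\[
y_{k+1}=(s_k/s_{k+1})\mathsf Dy_k+O(c_0)+O(s_*).
\]
The matrix is diagonal, with entries at least a constant larger than $1$. (In the symmetric case only the first coordinate is present.) So the polygonal line through $y_0,y_1,\dots$ can cross the unit sphere only transversally and outwards.

Suppose that it does so for all parameters. Then the exit point, or $y_0/|y_0|$ if $|y_0|\ge1$, is a continuous map from the ball of parameters to the sphere. However,
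\[
U_0=(\beta-\beta_t)\cH-\beta_t\cH(t)+O(|\lambda|+|\Phi|).
\]
The energy charge of $\cH$ is nonzero, and $\cH(t)$ has charge $(0,t)$. So on the boundary of the ball, $y_0$ is close to an invertible linear function of $(\beta-\beta_t,t)$, and the map has nonzero degree there. This is impossible.
\end{proof}

In Case A the hypothesis holds trivially, and the $Z_k^u$ converge to positive limits $C_u$. Then \eqref{main} and Proposition \ref{conv} give \eqref{plane}, with $\rho(\delta)=\pi(1/\delta)$ and $\mathsf A=\mathsf A_t$. Applying this to a Gibbs measure invariant under the original periods shows that $C_u$ depends only on the original type. The argument also allows $\Phi$ to depend continuously on $\beta$.

For a ferromagnet, the $\beta$ just found is the critical point. Indeed, the plus state has no long-range order and infinite susceptibility, and the phase transition is sharp \cite{ABF}.

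\begin{prop}\label{power}
For a critical symmetric planar model, $r^{1/8}\pi(r)$ converges to a positive limit.
\end{prop}
\begin{proof}
Superimpose on $G^\circ$ a square or triangular lattice with the same symmetry, meeting it in finitely many points per period. Declare these points to be sites. By the series law, subdividing edges changes neither model. Interpolate linearly between the two sets of couplings, and rescale so as to stay critical. This gives a continuous path of symmetric critical planar models.

Each model on the path is a small symmetric perturbation of its neighbours. At the two ends, first sum out the finite clusters of decoupled sites, which produces a small even finite-range $\Phi$. By \eqref{main} in Case A with $t=0$, nearby models on the path have asymptotically proportional two-point functions. So the claimed property is locally constant along the path. It holds at the isoradial end by \cite{CIM}.
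\end{proof}

This proves the full-plane part of Theorem \ref{A}.

\section{The crossover and proof of Theorem \ref{B} in the plane}\label{s5}
We are in Case B, so that $\lambda_k=\beta\lambda\bar Z_k^2\ell_k^{7/4-\alpha}$.

\begin{prop}\label{loop}
Fix $n$, and suppose that the flow is admissible up to $k+n$. Then
\[
\log(\bar Z_{k+n}/\bar Z_k)=-\lambda_k\big(\fb\,n\log L+O(1)+o(1)\big),\qquad\text{with }\fb>0 .
\]
The $O(1)$ does not depend on $n$. The $o(1)$ tends to zero as $k\to\infty$, $\lambda_k\to0$ and $\alpha\to7/4$.
\end{prop}
\begin{proof}
Fix a representative site $a$. By Proposition \ref{flow}(2),
\[
\log(Z^a_{j+1}/Z_j^a)=z_j(V_j)+O(\lambda_j^2),\qquad z_j(V)=Q_\sigma\big(D^2\cR(0)[V,S_j^a]\big),
\]
and $|z_j(V)|\le C\|V\|_{j,\infty}$.

\textbf{Step 1: a linear flow.} Let $c_u$ be the value of $Z_k^u/\bar Z_k$ at the representative of $u$, averaged over rotations. Consider the kernel
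\[
\mathsf K_{uv}=c_uc_v|u-v|^{-15/4}\psi(|u-v|/\kappa_k).
\]
Here $\psi$ is smooth, supported in $[2,2L^n]$, and equal to $1$ on $[L,L^n]$. We add to $\psi$ a multiple of a fixed bump in $[2,L]$, so that $V_k'=\sum\mathsf K_{uv}S_k^uS_k^v$ has total energy charge zero. By Propositions \ref{conv} and \ref{ope}, $Q_E(S_0^uS_0^v)$ is asymptotic to a nonzero multiple of $|u-v|^{3/4}$. So $\psi$ is bounded uniformly in $n$, and as $k\to\infty$ it converges to a function with
\begin{equation}\label{neutral}
\int\psi(r)r^{-2}dr=0 .
\end{equation}
Starting from $U'_k=0$, evolve $V'_k$ by the linearised recursion. That is, $V'_j$ is $\Gamma U'_j$ plus the terms $\mathsf K_{uv}(1-\vartheta(|u-v|/\kappa_j))S_j^uS_j^v$, and the pairs reached by the cutoff are absorbed in $U'_{j+1}$.

By Proposition \ref{flow}, the pairs absorbed in $U_{j+1}/\lambda_k$ and in $U'_{j+1}$ differ by some $e_j$ in norm. This is $o(1)$, except for boundedly many $j$ at each end of $[k,k+n]$, where it is $O(1)$. The difference $\Delta_j=U_j/\lambda_k-U'_j$ therefore satisfies
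\[
\|\Delta_{j+1}\|\le\tfrac14\|\Delta_j\|+C|q_j(\Delta_j)|+Ce_j,\qquad q_{j+1}(\Delta_{j+1})=Lq_j(\Delta_j)+O(e_j).
\]
Both $\|\Delta_k\|$ and $q_{k+n}(\Delta_{k+n})$ are $O(1)$. Solving the second recursion backwards and the first forwards gives $\sum_j\|\Delta_j\|=O(1)+o(1)$. The pairs not yet absorbed are compared by \eqref{tail}. It thus suffices to show that
\[
\sum_{j=k}^{k+n}z_j(V_j')=-\fb\,n\log L+O(1)+o(1).
\]

\textbf{Step 2: telescoping.} For even local $F$, put $[F]_j=Q_\sigma(S_j^aF)-\E F$. Since conditional expectations preserve $Q_\sigma$, Lemma \ref{map}(2) gives
\[
[F]_j=[\cL F]_{j+1}+z_j(F).
\]
For distant translates, Proposition \ref{ope} gives $[\tau_xF]_j=Q_E(F)b(x)+O(|x|^{-2})$, where $b(x)=O(1/|x|)$ does not depend on $F$. If all charges of $F$ vanish, it gives $[\tau_xF]_j=O(|x|^{-3})$.

Let $\varphi$ be a smooth radial cutoff, equal to $1$ near $0$, and let $x_P$ be the barycentre of $P$. Define
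\[
\cB_j(V)=\sum_P\varphi(x_P/N)[V_P]_j,\qquad N\to\infty .
\]
Displacing a term $F$ and all its translates by a vector $v$ changes $\cB_j$ by $Q_E(F)\,v\cdot\sum_xN^{-1}\nabla\varphi(x/N)b(x)+O(1/N)$. The displacements made by $\cL$ and $\Gamma$ are symmetric, so the sum of the vectors $Q_E(F)v$ vanishes. Hence
\[
\cB_j(V'_j)=\cB_{j+1}(V'_{j+1})+z_j(V_j')+O(1/N).
\]
At $j=k+n+1$ all pairs have been absorbed. Then $V'_j$ is a sum of translates of one function $f_0$ of size $O(1)$. Its energy charge vanishes by construction, and its other charges vanish by symmetry. So $\cB_j(V'_j)=O(1)$, and the sum to be computed is $\cB_k(V_k')+O(1)$.

\textbf{Step 3: the continuum limit.} Group the pairs of $V'_k$ symmetrically, according to the vertices of the $(k+n+1)$-tiling nearest to their midpoints. All charges of each group vanish. So the sum over groups converges absolutely, uniformly in $k$.

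Pairs with an endpoint within $C\ell_k$ of $a$ contribute $O(1)$, both on the lattice and in the integral below. For the other pairs, Propositions \ref{conv} and \ref{ope}(2) and formula \eqref{cft} give
\[
[S_k^uS_k^v]_k=|u-v|^{-1/4}(\mathsf F-1+o(1)),\qquad
\mathsf F=\Big(\frac{|u-a|+|v-a|+|u-v|}{2\sqrt{|u-a||v-a|}}\Big)^{1/2}.
\]
Take $|u-v|=1$, and let $y$ be the position of $a$ relative to the midpoint. Use elliptic coordinates, in which $|u-a|,|v-a|=\frac12(c\pm\cos\phi)$ with $c=\cosh\mu$. Then
\[
d^2y=\tfrac14(c^2-\cos^2\phi)\,d\mu\,d\phi,\qquad\mathsf F=(c+1)^{1/2}(c^2-\cos^2\phi)^{-1/4}.
\]
Let $g(\mu)=O(1/c)$ be the bracket in \eqref{bdef}. The integral of $\mathsf F-1$ over the ellipse $\mu\le\mu_0$ is $\frac\pi2\int_0^{\mu_0}(\frac c2-g)\,d\mu$. This ellipse lies within $O(1/Y)$ of the circle of radius $Y=e^{\mu_0}/4$. By scaling, for general $r=|u-v|$,
\[
\int_{|y|\le Y}(\mathsf F-1)\,d^2y=\frac\pi2Yr-\frac\fb\pi r^2+o(1)\qquad(Y\to\infty).
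\]
The first term cancels by \eqref{neutral}. The $c_u$ have mean one per unit area, and the pairs are unordered. So the total is
\[
-\frac12\cdot2\pi\cdot\frac\fb\pi\int\psi(r)\frac{dr}r=-\fb\,n\log L+O(1).
\]

\textbf{Step 4: positivity.} By Jensen's inequality, $g\ge(c+1)(c-\frac12)-(c+1)^{1/2}(c^2-\frac12)^{3/4}$. The right side is positive because, for $c\ge1$,
\[
(c+1)^2(c-\tfrac12)^4-(c^2-\tfrac12)^3=\tfrac12c^3-\tfrac3{16}c^2-\tfrac38c+\tfrac3{16}>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{B} in the plane]
Put $\epsilon=7/4-\alpha\ge0$. Given $\eta>0$, choose $n$ large in Proposition \ref{loop}. For large $k$ and small $\lambda_k$ and $\epsilon$, we get
\begin{equation}\label{beta}
\log(\lambda_{k+n}/\lambda_k)=n\log L\,\big(\epsilon-2\fb\lambda_k(1+\eta_k)\big),\qquad|\eta_k|\le\eta .
\end{equation}
Take first $\eta=1/2$. Over boundedly many scales, $\lambda_k$ changes by a bounded factor. So \eqref{beta} gives $\lambda_k\le C(\lambda+\epsilon)$ along every admissible flow. Proposition \ref{tune} thus applies, and provides the critical $\beta$. By \eqref{main}, for $|u-v|\asymp\ell_k$ and $k$ large,
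\[
\nu[\sigma_u\sigma_v]\asymp\bar Z_k^2\ell_k^{-1/4}=\frac{\lambda_k}{\beta\lambda}\,\ell_k^{-(2-\alpha)}.
\]

If $\epsilon>0$, then \eqref{beta} forces $\lambda_k\asymp\epsilon$ for all large $k$. This proves (2).

If $\epsilon=0$, then \eqref{beta} forces $\lambda_k\to0$. We may then take $\eta$ arbitrarily small, and we obtain $1/\lambda_k\sim2\fb\log\ell_k$. Hence $\bar Z_k^2\sim(2\fb\beta\lambda\log\ell_k)^{-1}$. By Proposition \ref{flow}(3), $Z_k^u/\bar Z_k$ converges to a constant $C_u$ depending only on the type, with the stated normalisation. Now \eqref{main} and Proposition \ref{conv} give \eqref{plane}.
\end{proof}

\section{Concluding argument in bounded domains}\label{s6}
It remains to prove \eqref{domain}. We first need an analogue of Proposition \ref{ope} at the boundary.

\begin{prop}\label{bdry}
Let $B_R$ be centred on $\partial\Omega/\delta$, with $R\le c_\Omega/\delta$. Let $f$ depend on the spins in $B_r$. With the frozen spins kept fixed, the oscillation of $\E_R^\xi f$ in $\xi$ is at most $C(r/R)^{5/4}\|f\|$, where $C$ does not depend on $\Omega$.
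\end{prop}
\begin{proof}
By iteration, it suffices to prove a bound $C\eps^{3/2}\|f\|$ for fixed small $\eps=r/R$, as $r\to\infty$ and the rescaled boundary becomes flat.

Merge the frozen sites into one spin, and multiply odd functions by it. Lemma \ref{fill} then holds with the same proof and unmarked fillings. We must bound $\E_{\omega'}u_\eta/\E_\omega u_\eta-1$, which is given by \eqref{det}. For the solutions below, $H_X=0$ on the frozen sites. We write $\dist$ for the distance to the boundary.

\textbf{Step 1: a Lipschitz estimate.} In balls centred on the boundary, we claim that
\begin{equation}\label{lip}
\max_{B_\varrho}X^2\le C\varrho^{-1}\max_{B_{2\varrho}}|H_X|.
\end{equation}
Let $z_0$ be a boundary point, and $z_1$ the point at distance $\varrho$ on the outer normal. By (P2), suitable real combinations of columns of $\sG$ near $z_1$ have primitives $\pm(1-\Re\frac{z_0-z_1}{z-z_1})+O(1/\varrho)$. Comparing with these barriers by (K2) gives $|H_X|\le C(1+\dist)\varrho^{-1}\max|H_X|$. Now apply (P4).

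\textbf{Step 2: bounds up to the boundary.} Without marks, both principles of (K2) hold. So Lemma \ref{apriori}, (P4) and \eqref{lip} give $|D_i(c,d)|\le C/(1+\dist c)$ in the region where the states agree. For a column $X$ of $D_i$, integrate $X^2$ from the boundary and use \eqref{lip}. For $1/\varrho\le\theta\le1$ this yields
\[
\max_{B_\varrho}X^2\le C\theta\max_{B_{3\varrho}}X^2+C/(\theta\varrho^2).
\]
Take $\theta$ small, and maximise $X^2$ times the squared distance to the boundary of a fixed ball. The first term is absorbed. We get $D_1=O(1/r)$ on the circle, and $D_2=O(1/R)$ in $B_{R/C}$, up to the boundary.

\textbf{Step 3: the limit.} For a limit $f$ of columns of $RD_2$, the function $\Re\int f^2$ vanishes on the flat boundary. By reflection $f^2$ is analytic there, so $f$ is uniformly $\frac12$-H\"older, and $f(0)^2$ lies on a fixed real line. The same holds for real combinations of columns. So the values $f(0)$ all lie on one real line.

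By antisymmetry, the limiting kernel therefore vanishes at $(0,0)$. It is thus $O(\eps^{1/2})$ at distance $\asymp\eps$ from that point. By Step 2 and dominated convergence, the Hilbert--Schmidt norm of $MD_2M^T$ is $O(\eps^{3/2})+o(1)$. That of $D_1$ on the circle is $O(1)$. The claim follows from \eqref{det}.
\end{proof}

\begin{proof}[End of the proofs of Theorems \ref{A} and \ref{B}]
We are in Case A, or in Case B with $\alpha=7/4$, so $s_k\to0$. Let $\cR^\Omega$ be defined like $\cR$, but without resampling frozen spins. Lemma \ref{map} holds for it, and it agrees with $\cR$ on \emph{inner} polymers, those with no frozen site.

Run the construction of Section \ref{s4} with $\cR^\Omega$ and the same $(\beta,t)$, for $\ell_k\le c_\Omega/\delta$. The sum in \eqref{V} is restricted to pairs in $\Omega^\delta$. Write the short part as $\Gamma U_k+\tilde U_k$ and the single sources as $W_k^u+\tilde W_k^u$, applying $\Gamma$ and $\sharp$ only to the full-plane parts. By induction, all differences from the full-plane flow vanish on inner polymers. Terms with no free spin are constant and can be dropped. So $\tilde U_k$ and $\tilde W_k^u$ live on polymers that meet both $\Omega^\delta$ and its complement.

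Such a polymer of diameter $d\ell_k$, with $d\le L$, lies in a boundary strip that has $CLd$ tiles per larger tile. The linear estimates are then as follows, with $C$ independent of $L$.
\begin{itemize}
\item For $\tilde U_k$, subtract constants and use Proposition \ref{bdry}. The factor is at most
\[
C\sum_{d\text{ dyadic}}Ld\,(d/L)^{5/4}d^{-3}+CL^2L^{-3}\le CL^{-1/4}.
\]
\item For $\|\tilde W^\bullet_k\|^\Sigma$, the factor is at most $CL^{3/2}$ by \eqref{gain}. For the family of pairs it is at most $CL^2$. Meanwhile $m_k$ grows at least by $cL^{11/6}$.
\end{itemize}
By induction, for large $L$ and small $s_*$, the two families of sources have $\Sigma$-norms $O(m_k)$ and $O(m_k^2)$. So \eqref{tail} holds in the domain. The inhomogeneous term in the recursion for $\tilde U_k$ is then $O(s_k)$, and $\|\tilde U_k\|_k=O(s_k)$. This closes the induction.

Let $u=a^\delta$ and $v=b^\delta$. Stop at a scale $\ell_k\asymp1/\delta$ such that $\kappa_k$ is much smaller than the distances between $u$, $v$ and the boundary. The polymers of $\tilde W_j^u$ join $u$ to the boundary, so they gain $CL^{-1/2}$ at each step. As in Step 2 of Proposition \ref{flow}, we get $\|\tilde W_k^u\|=O(s_k\pi_k\bar Z_k)$, and the pair source is $O(s_k\pi_k^2\bar Z_k^2)$. The domain now meets boundedly many tiles, so the remaining interaction is $O(s_k)$ in total. Therefore
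\[
\nu_{\Omega^\delta}[\sigma_u\sigma_v]=Z_k^uZ_k^v\big(\E_{\Omega^\delta}[S_0^uS_0^v]+O(s_k\pi_k^2)\big).
\]

Finally, apply Theorem \ref{Mah} to the reference model. Proposition \ref{ope}(2) removes the dependence on types. The constant is fixed by letting two points merge, since by (P5) the domain and full-plane correlations then become asymptotically equal. This gives
\[
\frac{\E_{\Omega^\delta}[S_0^uS_0^v]}{\E[S_0^uS_0^v]}\longrightarrow\frac{\langle\sigma_{\mathsf Aa}\sigma_{\mathsf Ab}\rangle_{\mathsf A\Omega}}{\langle\sigma_{\mathsf Aa}\sigma_{\mathsf Ab}\rangle_\C}.
\]
Comparing with \eqref{main} and \eqref{plane} proves \eqref{domain}.
\end{proof}

\end{document}
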